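\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\Pb{\mathbf P}
\newcommand\Ex{\mathbf E}
\newcommand\Lam{\Lambda}
\newcommand\calN{\mathcal N}
\newcommand\calS{\mathcal S}
\newcommand\calA{\mathcal A}
\newcommand\vol{\operatorname{vol}}
\newcommand\ex{\operatorname{ex}}
\newcommand\Tor{\operatorname{Tor}}

\begin{document}
\title{Milnor $K$-theory of finitely generated fields in large degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the Milnor $K$-groups of a field of finite transcendence degree over $\QQ$ are torsion above a bound which depends only on the transcendence degree. This is the qualitative form of the Bass--Tate conjecture in characteristic zero. We deduce that the rational motivic cohomology of such a field vanishes in a linear range next to the diagonal, and that the rational homology of its general linear groups stabilizes with slope greater than one.
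\end{abstract}
\maketitle

\section{Introduction}

\subsection{The question of Bass and Tate}
Let $F$ be a field. Its Milnor ring $K^M_*(F)$ is the quotient of the tensor algebra of $F^*$ by the relations $a\otimes(1-a)=0$. Bass and Tate \cite{BT} showed that for a number field with $r_1$ real places one has $K^M_n(F)=(\ZZ/2)^{r_1}$ for all $n\geq3$. They asked whether, in general, $K^M_n(F)$ is torsion once $n$ exceeds the Kronecker dimension of $F$. The expected positive answer is called the \emph{Bass--Tate conjecture}. For a field of transcendence degree $d$ over $\QQ$ it predicts torsion for $n\geq d+2$.

In characteristic zero little is known beyond number fields. Milnor's exact sequence \cite{Mi} settles the case of $E(x)$, where $E$ is a number field. If $F$ has degree $g$ over $E(x)$, then by a lemma from \cite{BT} the $K^M_*(E(x))$-module $K^M_*(F)$ is generated in degrees less than $g$, so that $K^M_n(F)$ is torsion for $n\geq g+2$. This bound depends on the curve. It therefore gives nothing for $\QQ(x,y)$, which has the function fields of all curves over number fields among its residue fields. To our knowledge, $K^M_n(\QQ(x,y))$ was not known to be torsion for any $n$.

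The norm residue theorem \cite{Vo} shows that, apart from the contribution of orderings, the groups in question are uniquely divisible for large $n$. The difficulty is to show that a uniquely divisible group is zero. See \cite{HS} for recent results of this kind on higher Chow groups, where vanishing is deduced from the motivic Bass conjecture.

\subsection{The vanishing theorem}
We show (cf. Theorem \ref{main}(1)) that there is an integer $n(d)$ such that $K^M_n(F)$ is torsion for all $n\geq n(d)$ and all fields $F$ of transcendence degree at most $d$ over $\QQ$. In this range the group can be computed: it consists of the continuous $\ZZ/2$-valued functions on the space of orderings of $F$, as it does for number fields.

Combining this with the work of Galatius, Kupers and Randal-Williams \cite{GKRW}, we find that
$$
H_{n+i}(GL_n(F),GL_{n-1}(F);\QQ)=0\quad\text{and}\quad H^{n-i}(F,\QQ(n))=0
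$$
for $n\geq(n(d)+3)(i+1)$. For arbitrary infinite fields, the stability theorem of Nesterenko and Suslin \cite{NS} gives the first vanishing for $i<0$. Slope $4/3$ is obtained in \cite{GKRW} under the assumption that $K_2(F)$ is torsion.

\subsection{The method}
A solution of the equation $\sum a_ix_i^2=0$ allows one to divide the symbol $\{a_1,\dots,a_n\}$ by $2$. Suppose that the $x_i$ can always be found with degree and height no larger than the bounds imposed on the $a_i$. Then finitely many symbols generate a $2$-divisible group, and such a group is finite.

We find the $x_i$ by the circle method, on average over the coefficients as in \cite{BD}. In coordinates we get a system of quadratic equations, and the number of unknowns is only a constant multiple of the number of equations. For non-singular systems this range was reached by Rydin Myerson \cite{RM}. Our systems are singular, and we use their multiplicative structure instead. At the finite places we pass to large residue fields and minimize the system, following ideas of Heath-Brown \cite{HB} and Leep \cite{Leep}. The circle method leaves an exceptional set of coefficients, which we avoid by means of a second, linear, relation between symbols.

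\subsection{Further questions}
Our $n(d)$ grows exponentially with $d$, and we do not obtain the conjectural value $d+2$. In particular, we say nothing about $K^M_3$ of the function field of a curve over a number field. It would be interesting to know whether $n(d)$ can be taken polynomial in $d$.

\subsection{Organization of the paper}
Section \ref{S:gen} contains the formal part of the argument, and Section \ref{S:ex} illustrates it in a classical case. In Section \ref{S:main} we state Theorem \ref{main} and reduce it to symbols in general position. Sections \ref{S:sums}--\ref{S:count} deal with the equation $\sum a_ix_i^2=0$. The assertions about Milnor $K$-theory are proved in Section \ref{S:good}, and the remaining ones in Section \ref{S:GL}.

\section{Generalities on symbols}\label{S:gen}

\subsection{Exchanges}
For $a=(a_1,\dots,a_n)\in(F^*)^n$ we write $\{a\}$ for its class in $K^M_n(F)$. For $I\subset\{1,\dots,n\}$ we put $a_I=(a_i)_{i\in I}$. Given another family $t=(t_i)_{i\in J}$ and $I\subset J$, we denote by $a[t_I]$ the tuple obtained from $a$ by replacing $a_i$ with $t_i$ for $i\in I$. We call these tuples the \emph{exchanges} of $a$ by $t$.

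\begin{Lem}\label{exchange}
Let $J\neq\emptyset$, let $\ell\geq1$, and suppose that $\sum_{i\in J}a_it_i^\ell=0$ with all $t_i\in F^*$. Then
$$
\{a\}=-\sum_{\emptyset\neq I\subset J}\ell^{|I|}\{a[t_I]\}.
$$
\end{Lem}

\begin{proof}
A symbol vanishes if some of its entries add up to zero; this follows from \cite[Lemma 1.3]{Mi} and skew-symmetry. Apply this after replacing $a_i$ by $a_it_i^\ell$ for all $i\in J$, and expand.
\end{proof}

\subsection{Closed sets}\label{closed}
We call a \emph{finite} set of $n$-tuples \emph{closed} if the subgroup $G\subset K^M_n(F)$ generated by their symbols satisfies $G=2G$. Since $G$ is finitely generated, it is then finite. Thus every integral combination of symbols from a closed set is torsion.

\section{An example}\label{S:ex}

Let $F=\FF_q(z)$, and consider all $6$-tuples of non-zero polynomials of degree at most $N$. Let us look for $x_i$ of degree at most $N$ with $\sum a_ix_i^2=0$. This is a system of $3N+1$ quadratic forms in $6N+6$ unknowns, so it has a non-zero solution by the Chevalley--Warning theorem. Lemma \ref{exchange}, with $J$ the support of the solution, shows that our set is closed. Hence $K^M_6(F)$ is torsion, which of course also follows from \cite{Mi}.

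What matters here is that the number $6$ does not depend on $N$. Over a number field we must bound the height as well as the degree, and we shall only be able to solve the equation for most $a$.

\section{The main result}\label{S:main}

\begin{Thm}\label{main}
For every $d\geq1$ there is an integer $n(d)=O(d^43^{8d})$ such that the following holds for every field $F$ of transcendence degree at most $d$ over $\QQ$.
\begin{enumerate}
\item The group $K^M_n(F)$ is torsion for $n\geq n(d)$.
\item For $n\geq n(d)$ it is isomorphic to the group of continuous $\ZZ/2$-valued functions on the space of orderings of $F$. In particular, it is zero if $F$ is not formally real.
\item If $i\geq0$ and $n\geq(n(d)+3)(i+1)$, then
$$H_{n+i}(GL_n(F),GL_{n-1}(F);\QQ)=0.$$
\item For the same $i$ and $n$, the motivic cohomology group $H^{n-i}(F,\QQ(n))$ is zero.
\end{enumerate}
\end{Thm}

\subsection{The constants}\label{constants}
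Let $A$ be the absolute constant of Lemma \ref{weyl} below. We put
$$
m=2d+1,\qquad k_0=3^{m+1}A,\qquad k=(2d+2)k_0,\qquad s=k+28k_0,
$$
$$
b=100s(k+2)k+2k,\qquad n(d)=sb.
$$
For (1) it is enough to treat a single symbol $\{f_1,\dots,f_n\}$ with $n=n(d)$. We may assume that $F$ is finitely generated. Since $K^M_n(F)$ embeds into $K^M_n(F(t))$, we may also assume that its transcendence degree equals $d$.

By resolution of singularities, $F=E_0(X)$, where $X$ is a smooth projective geometrically integral variety over a number field $E_0$, and the components $D_\alpha$ of the divisors of the $f_i$ have simple normal crossings. Embed $X$ into $\mathbb P^m$, with coordinates $z_0,\dots,z_m$ such that $z_0$ is not identically zero on $X$. Let $B=\bigoplus B_j$ be the homogeneous coordinate ring.

\begin{Lem}\label{position}
Modulo torsion, $\{f_1,\dots,f_n\}$ is an integral combination of symbols $\{g_1/g_1',\dots,g_n/g_n'\}$ of the following kind: the $g_i,g_i'$ are non-zero elements of some $B_h$, and at every point of $X$ at most $2d$ of the products $g_ig_i'$ vanish.
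\end{Lem}

\begin{proof}
All auxiliary divisors below are chosen one after another as general members of very ample systems. This ensures that any $d+1$ divisors taken from among them and the $D_\alpha$ have empty intersection.

For a large $h_0$ and each pair $(i,\alpha)$, choose $P_{i\alpha}\in|\mathcal O(h_0)(-D_\alpha)|$ and $P'_{i\alpha}\in|\mathcal O(h_0)|$. Let $\phi_{i\alpha}$ be a function with divisor $D_\alpha+P_{i\alpha}-P'_{i\alpha}$. Then $f_i$ is a product of powers of the $\phi_{i\alpha}$ and of a function $\phi_{i0}$ whose divisor involves only the $P_{i\alpha},P'_{i\alpha}$ with this $i$. By multilinearity we are reduced to symbols $\{\phi_{1\alpha_1},\dots,\phi_{n\alpha_n}\}$.

Suppose that an index $\alpha\neq0$ occurs in the positions $i_1<\dots<i_p$. For $j\geq2$, replace the entry in position $i_j$ by $\phi_{i_j\alpha}/\phi_{i_{j-1}\alpha}$. This changes the symbol only by $2$-torsion. Having done this for all $\alpha$, we get a symbol $\{\psi_1,\dots,\psi_n\}$ in which each of our divisors occurs in at most two entries.

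Finally, take $h$ large and choose $g_i\in B_h$ whose divisor is the sum of the divisor of zeros of $\psi_i$ and one more auxiliary divisor. Put $g_i'=g_i/\psi_i$. A point lies on at most $d$ of the divisors, and each of them occurs for at most two values of $i$.
\end{proof}

\subsection{The setup}\label{setup}
Fix a symbol $\xi=\{g_1/g_1',\dots,g_n/g_n'\}$ as in Lemma \ref{position}. By the Nullstellensatz we can choose $N\geq(m+1)h$ such that
\begin{equation}\label{null}
\sum_{i\in J}\hat g_iB_{2N-h}=B_{2N}\qquad\text{whenever }|J|=2d+1\text{ and }\hat g_i\in\{g_i,g_i'\}.
\end{equation}
Proposition \ref{finite} will specify a number $q_0$ depending only on $s$, $\dim B_N$ and $\dim B_{3N}$. Let $E$ be obtained from $E_0$ by adjoining a root of unity of odd prime order at least $q_0$. Then $E$ is totally imaginary, and all its residue fields have at least $q_0$ elements. By the transfer, it suffices to show that $\xi$ is torsion in $K^M_n(E(X))$.

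Let $\Lam_j\subset B_j\otimes_{E_0}E$ be the $\mathcal O_E$-span of the monomials of degree $j$. Then $\Lam_i\Lam_j=\Lam_{i+j}$. After multiplying by an integer we may assume that $g_i,g_i'\in\Lam_h$. Let $R_j$ be the rank of $\Lam_j$ over $\ZZ$, and put $R=R_{3N}$. We fix a $\ZZ$-basis of each $\Lam_j$. For a tuple $a$ of non-zero elements of $\Lam_N$ we put $\{a\}=\{a_1/z_0^N,\dots,a_n/z_0^N\}$. Lemma \ref{exchange} applies to such tuples.

From now on, constants implied by $\ll$ and $O$ may depend on all these data. They never depend on the parameters $T,H,Y,M$ introduced later.

\section{Sums of products}\label{S:sums}

\subsection{Random elements}
Let $T$ be a large integer. By a \emph{random integer} we mean the difference of two independent uniform elements of $\{1,\dots,T\}$. A \emph{random element} of a lattice with a basis has independent random integers as coordinates. Different random elements are independent unless we say otherwise. Put $e(\vartheta)=e^{2\pi i\vartheta}$, and let $\|\vartheta\|$ be the distance to the nearest integer. A random integer $u$ takes each value with probability at most $1/T$, and
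\begin{equation}\label{fejer}
0\leq\Ex\,e(\vartheta u)\leq\min\bigl(1,(2T\|\vartheta\|)^{-2}\bigr).
\end{equation}
If $u$ is a random element and $\lambda$ is a homomorphism of lattices, then $\lambda(u)$ is a difference of two independent variables with the same law. By the Cauchy--Schwarz inequality,
\begin{equation}\label{peak}
\Pb(\lambda(u)=c)\leq\Pb(\lambda(u)=0)\qquad\text{for every }c.
\end{equation}
By conditioning, it follows that $\Pb(\lambda(u)=0)$ can only grow when some coordinates of $u$ are replaced by zero.

\begin{Lem}\label{weyl}
There are absolute integer constants $A_0,A$ such that for $\ell\in\{2,3\}$ and random integers $u_j,u_{ij}$ the following holds.
\begin{enumerate}
\item If $\Ex\,e(\vartheta u_1\cdots u_\ell)\geq\eta$ with $0<\eta\leq1/2$, then $\|q\vartheta\|\leq\eta^{-A_0}T^{-\ell}$ for some integer $1\leq q\leq\eta^{-A_0}$.
\item $\Pb\bigl(\sum_{i=1}^Au_{i1}\cdots u_{i\ell}=0\bigr)\ll T^{-\ell}$.
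\end{enumerate}
\end{Lem}

\begin{proof}
We use Vinogradov's lemma in the form \cite[Lemma 3.2]{GT}: if $0<\delta<1/2$, $\epsilon\leq\delta/4$, and $\|\alpha u\|\leq\epsilon$ for at least $\delta T$ integers $u\in[1,T]$, then $\|q\alpha\|\leq\delta^{-O(1)}\epsilon/T$ for some $1\leq q\leq\delta^{-O(1)}$. All constants in this proof are absolute.

In (1) we may assume that $T$ exceeds a large power of $1/\eta$, since otherwise $q=1$ works. By \eqref{fejer} we have $\|\vartheta u_2\cdots u_\ell\|\leq1/(\eta T)$ with probability at least $\eta/2$. If $\ell=2$, we apply the quoted lemma. If $\ell=3$, we apply it in the variable $u_2$, for each of $\gg\eta T$ values of $u_3$. By the pigeonhole principle a single $q\leq\eta^{-O(1)}$ satisfies $\|q\vartheta u_3\|\leq\eta^{-O(1)}T^{-2}$ for $\eta^{O(1)}T$ values of $u_3$, and we apply the lemma again.

By (1), the set where $\Ex\,e(\vartheta u_1\cdots u_\ell)\geq\eta$ has measure at most $2\eta^{-2A_0}T^{-\ell}$. The probability in (2) is the integral of the $A$-th power of this expectation. So we can take $A=2A_0+1$.
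\end{proof}

The next lemma extends (2) to polynomials, with a number of summands that will not depend on their degree.

\begin{Lem}\label{poly}
Let $\ell\in\{2,3\}$, let $\calS_1,\dots,\calS_\ell$ be finite sets of monomials, and put $\calS=\calS_1\cdots\calS_\ell$. Suppose that there are $\kappa$ tuples of monomials $(\rho_{\iota1},\dots,\rho_{\iota\ell})$ such that every element of $\calS$ can be written as $(\beta\rho_{\iota1})\cdots(\beta\rho_{\iota\ell})$, for some $\iota$ and some monomial $\beta$ with $\beta\rho_{\iota j}\in\calS_j$ for all $j$. Let $u_{ij}$ be random integral combinations of the monomials in $\calS_j$. Then
$$
\sup_c\ \Pb\Bigl(\sum_{i=1}^{A\kappa}u_{i1}\cdots u_{i\ell}=c\Bigr)\ll T^{-\ell|\calS|}.
$$
\end{Lem}

\begin{proof}
Fix one such expression for each element of $\calS$. Let $C_\iota$ be the set of those $\beta$ which are used with $\iota$, and put $\rho_\iota=\prod_j\rho_{\iota j}$. The monomials $\beta^\ell\rho_\iota$, $\beta\in C_\iota$, are distinct and exhaust $\calS$.

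Assign $A$ summands to each $\iota$. By \eqref{peak}, applied to one factor at a time, we may take $c=0$ and keep only the coefficients of the monomials in $C_\iota\rho_{\iota j}$. So it suffices to prove that
\begin{equation}\label{induct}
\Pb\Bigl(\sum_\iota\rho_\iota\sum_{i=1}^Av_{\iota i1}\cdots v_{\iota i\ell}=0\Bigr)\ll T^{-\ell\sum|C_\iota|},
\end{equation}
where the $v_{\iota ij}$ are random combinations of the monomials in $C_\iota$. We prove this by induction on $\sum|C_\iota|$, assuming only that the $\beta^\ell\rho_\iota$ are distinct.

Let $\gamma=\beta^\ell\rho_\iota$ be the largest of them in the lexicographic order. The summands with other values of $\iota$ contain only smaller monomials, and $\beta$ is the largest element of $C_\iota$. Hence the coefficient of $\gamma$ in the sum is $\sum_{i}\prod_jc_{ij}$, where $c_{ij}$ is the coefficient of $\beta$ in $v_{\iota ij}$. It vanishes with probability $\ll T^{-\ell}$.

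Now condition on the $c_{ij}$. The sum is an affine function of the remaining coefficients of the first factors. By \eqref{peak}, replacing all $c_{i1}$ by zero can only increase the conditional probability that it vanishes. The same then applies to the $c_{i2}$, and so on. Thus the conditional probability is at most the left hand side of \eqref{induct} with $\beta$ removed from $C_\iota$.
\end{proof}

\begin{Prop}\label{moment}
Let $(j_1,\dots,j_\ell)$ be one of $(N,N)$, $(N-h,N)$, $(N,N,N)$, and let $j$ be the sum of its entries. For random $u_{ir}\in\Lam_{j_r}$ we have
$$
\sup_c\ \Pb\Bigl(\sum_{i=1}^{k_0}u_{i1}\cdots u_{i\ell}=c\Bigr)\ll T^{-\ell R_j}.
$$
\end{Prop}

By conditioning, the same bound holds for any larger number of summands.

\begin{proof}
Put $f=[E:\QQ]$. Let $\calS_r$ consist of the monomials of bidegree $(j_r,f-1)$ in the variables $z_0,\dots,z_m$ and $y_0,y_1$.

Suppose first that the $j_r$ are equal. Write an element of $\calS$ as $\beta^\ell\rho$, where all exponents of $\rho$ are less than $\ell$. Both degrees of $\rho$ are divisible by $\ell$. So there are at most $\ell^{m+1}$ possibilities for $\rho$, and each is a product of $\ell$ monomials of equal bidegree.

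In the case $(N-h,N)$, every element of $\calS$ is divisible by some $z_i^h$. We treat the quotient as before and attach $z_i^h$ to the second factor. This needs at most $(m+1)2^{m+1}\leq3^{m+1}$ pairs. In all cases Lemma \ref{poly} applies with $A\kappa\leq k_0$.

Let $\omega\in\mathcal O_E$ generate $E$, and let $\nu$ be the index of $\ZZ[\omega]$ in $\mathcal O_E$. Let $\varphi$ be the substitution $y_0=1$, $y_1=\omega$, followed by restriction to $X$. Then $\nu\Lam_{j_r}\subset\varphi(\ZZ\calS_r)\subset\Lam_{j_r}$. Let $\tilde u\in\ZZ\calS_r$ be random with parameter $CT$ in place of $T$, where $C$ is a large constant. Every possible value of $\nu u_{ir}$ has $\gg T^{|\calS_r|-R_{j_r}}$ preimages with coefficients at most $CT/2$ in absolute value. Hence the law of $\nu u_{ir}$ is bounded by a constant multiple of the law of $\varphi(\tilde u)$.

It remains to bound the probability that $\varphi(\sum_i\tilde u_{i1}\cdots\tilde u_{i\ell})$ takes a given value. This value has $\ll T^{\ell(|\calS|-R_j)}$ preimages with coefficients $O(T^\ell)$. By Lemma \ref{poly}, each of them has probability $\ll T^{-\ell|\calS|}$.
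\end{proof}

\section{Local densities}\label{S:local}

\subsection{Finite fields}
Let $Q:\FF_q^p\to\FF_q^r$ be a homogeneous quadratic map. Each linear form $\theta$ on $\FF_q^r$ gives a quadratic form $\theta Q$. We say that $Q$ is \emph{reduced} if the following holds: whenever $\theta_1,\dots,\theta_j$ are linearly independent and all $\theta_iQ$ vanish on a subspace of codimension $\rho$, one has $\rho\geq7j$. A zero of $Q$ is \emph{non-singular} if the differential of $Q$ is surjective there.

The next lemma is a variant, with more room, of the corresponding step in \cite{HB}. The use of tangent spaces to rank strata is as in \cite{AKZ}.

\begin{Lem}\label{field}
A reduced map has at least $(1-C_1q^{-2})q^{p-r}$ non-singular zeros, where $C_1$ depends only on $p$ and $r$.
\end{Lem}

\begin{proof}
In this proof the constants depend only on $p$ and $r$. Let $\rho(\theta)$ be the rank of the polar bilinear form of $\theta Q$, and let $W_\theta$ be its kernel.

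Take $\theta\neq0$ with $\rho(\theta)=\rho$, and consider the scheme $Z_\rho$ defined by the minors of size $\rho+1$ of the polar form. Its tangent space at $\theta$ consists of those $\theta'$ whose polar form vanishes on $W_\theta\times W_\theta$. Let $j$ be the dimension of this space. We have $j\geq1$, since the space contains $\theta$. For such $\theta'$, the restriction of $\theta'Q$ to $W_\theta$ is zero if $q$ is odd, and is the square of a linear form if $q$ is even. So all these forms vanish on a subspace of codimension at most $\rho+j$, whence $\rho\geq6j$.

It follows that $\rho\geq6$, and that all components of $Z_\rho$ through $\theta$ have dimension at most $\rho/6$. The sum of the degrees of the components is bounded, by B\'ezout's theorem. Therefore
$$
\#\{\theta:\rho(\theta)=\rho\}\ll q^{\rho/6}.
$$
The normalized Gauss sum of $\theta Q$ has absolute value at most $q^{-\rho(\theta)/2}$. Summing over $\theta$, we see that $Q$ has $q^{p-r}(1+O(q^{-2}))$ zeros.

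A singular zero lies in $W_\theta$ for some $\theta\neq0$. Put $\rho=\rho(\theta)$. On $W_\theta$ the polar form of any $\theta'Q$ has rank at least $\rho(\theta')-2\rho$. So the number of zeros in $W_\theta$ is at most
$$
q^{p-\rho-r}\sum_{\theta'}\min\bigl(1,q^{\rho-\rho(\theta')/2}\bigr)\leq q^{p-\rho-r}\sum_{\theta'}q^{\rho/3-\rho(\theta')/6}\ll q^{p-r-2\rho/3}.
$$
Summing over $\theta\neq0$ gives $O(q^{p-r-3})$ singular zeros.
\end{proof}

\subsection{The finite places}
For $a,x\in\Lam_N^s$ put
$$
Q_a(x)=\sum_{i=1}^sa_ix_i^2\in\Lam_{3N}.
$$
We use the same notation after extension of scalars. A hat denotes profinite completion, and compact groups are given volume one. From now on $H$ runs through the factorials. For $a\in\widehat\Lam_N^s$ put
$$
\sigma_H(a)=H^R\vol\{x\in\widehat\Lam_N^s:\ Q_a(x)\in H\widehat\Lam_{3N}\}.
$$
This depends only on $a$ modulo $H$.

\begin{Prop}\label{finite}
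Let $C_1$ be the constant of Lemma \ref{field} for $p=s\dim B_N$ and $r=\dim B_{3N}$, and let $q_0^2\geq2C_1$. Then there is an integrable function $\Delta\geq1$ on $\widehat\Lam_N^s$ such that
$$
\liminf_{H\to\infty}\sigma_H(a)\gg\Delta(a)^{-14}.
$$
\end{Prop}

\begin{proof}
Divide $\{1,\dots,s\}$ into $28$ sets $I_\nu$, each with at least $k_0$ elements. For a character $\chi$ of $\widehat\Lam_{3N}$ put
$$
p_\nu(\chi)=\iint\chi\Bigl(2\sum_{i\in I_\nu}a_ix_iy_i\Bigr)dx\,dy,\qquad\Delta(a)=\sum_\nu\sum_\chi p_\nu(\chi).
$$
The number $p_\nu(\chi)$ is the volume of the kernel of a pairing, so it is positive. Its sum over the characters of order dividing $H$, averaged over $a$, equals $H^R$ times the probability that $2\sum_{I_\nu}a_ix_iy_i\equiv0$ modulo $H$. Random elements become uniform modulo $H$ as $T\to\infty$, and a box of side $O(T^3)$ contains $O(T^{3R}H^{-R})$ points $c$ with $2c\equiv0$. So by Proposition \ref{moment} this probability is $O(H^{-R})$. Hence $\Delta$ is integrable.

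Fix $a$ with $\Delta=\Delta(a)<\infty$. Consider pairs of open $\mathcal O_E$-submodules $U\subset\widehat\Lam_N^s$ and $V\subset\widehat\Lam_{3N}$ with $Q_a(U)\subset V$. If $\chi$ is trivial on $V$, then the pairing $\chi(2\sum_{i=1}^sa_ix_iy_i)$ maps $U$ to the dual of $\widehat\Lam_N^s/U$. Its kernel therefore has volume at least $\vol(U)^2$. In other words $\prod_\nu p_\nu(\chi)\geq\vol(U)^2$, and some $p_\nu(\chi)$ is at least $\vol(U)^{1/14}$. There are $1/\vol(V)$ such characters. Thus
$$
\vol(U)\leq\Delta^{14}\vol(V)^{14}.
$$
For the pair of full modules the ratio $\vol(U)/\vol(V)^7$ equals $1$. If this ratio is at least $1$, then the last inequality gives
\begin{equation}\label{volume}
\vol(U)\geq\vol(V)^7\geq\Delta^{-14}.
\end{equation}
Only finitely many pairs satisfy \eqref{volume}, so we can choose $(U,V)$ with maximal ratio.

Let $v$ be a finite place of $E$, with uniformizer $\pi$ and residue field of order $q_v$. We claim that the induced map $U_v/\pi U_v\to V_v/\pi V_v$ is reduced. Indeed, suppose that it sends a subspace of codimension $\rho$ into a subspace of codimension $j$. Replacing $U_v,V_v$ by the preimages of these subspaces multiplies the ratio by $q_v^{7j-\rho}$. Hence $\rho\geq7j$.

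By Hensel's lemma, $Q_a$ takes the uniform measure on the residue class of a non-singular zero to the uniform measure on $\pi V_v$. So Lemma \ref{field} shows that for every open subgroup $W\subset\pi V_v$,
$$
\frac{\vol\{x\in U_v:Q_a(x)\in W\}}{\vol(W)}\geq(1-C_1q_v^{-2})\frac{\vol(U_v)}{\vol(V_v)}.
$$
For large $H$ this applies to $W=H\Lam_{3N,v}$ at all $v$ dividing $H$, while $U_v$ and $V_v$ are the full modules at the other places. Thus $\sigma_H(a)\geq\vol(U)\prod_v(1-C_1q_v^{-2})$. The product is positive, because $q_v\geq q_0$ for all $v$. We conclude by \eqref{volume}.
\end{proof}

\subsection{The infinite places}
Since $E$ is totally imaginary, there is a uniform bound at infinity. We give $\Lam_j\otimes\RR$ the Euclidean norm of its basis.

\begin{Lem}\label{complex}
Let $a\in\Lam_N^s\otimes\RR$ have coordinates in $[-1,1]$, and let $0<\delta\leq1$. Then the set of $x$ with $|x|\leq1/2$ and $|Q_a(x)|\leq\delta$ has volume $\gg\delta^R$.
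\end{Lem}

\begin{proof}
An isomorphism of $E\otimes\RR$ with a power of $\CC$ turns $Q_a$ into a holomorphic quadratic map $\CC^{sR_N/2}\to\CC^{R/2}$. We may replace the norms by Hermitian ones. The sum in Proposition \ref{moment} vanishes when all $u_{i1}$ do, so $3R\leq k_0R_N$. In particular the source has dimension greater than $R/2$.

Every complex subspace of dimension $R/2+1$ contains a line on which $Q_a$ vanishes. The map $Q_a$ is uniformly Lipschitz on the unit ball. Hence $|Q_a|\leq\delta$ on a proportion $\gg\delta^R$ of the unit sphere of this subspace. Averaging over the Grassmannian gives the same bound on the whole sphere, and by homogeneity on the ball.
\end{proof}

\section{Counting solutions}\label{S:count}

\subsection{Exponential sums}
Let $\theta$ run through the torus $\operatorname{Hom}(\Lam_{3N},\RR/\ZZ)=(\RR/\ZZ)^R$. With random $x,y,z\in\Lam_N$ and a fixed $a\in\Lam_N$, put
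$$
S(\theta,a)=\Ex\,e(\theta(ax^2)),\qquad w(\theta)=\Ex\,e(2\theta(xyz))\in[0,1].
$$

\begin{Lem}\label{arcs}
\begin{enumerate}
\item For random $a$ we have $\Ex|S(\theta,a)|\leq w(\theta)^{1/4}$.
\item $\int w(\theta)^{k_0}d\theta\ll T^{-3R}$.
\item For every $\eta>0$ there is a constant $C_\eta$ such that $w(\theta)\geq\eta$ implies that $\theta$ is within $C_\eta T^{-3}$ of a point of order at most $C_\eta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $x=u-u'$, with $u,u'$ independent and uniform in a box. Applying the Cauchy--Schwarz inequality in $u$ and then in $u'$ gives $|S(\theta,a)|^4\leq\Ex_{x,y}\,e(2\theta(axy))$. This implies (1). Part (2) follows from Proposition \ref{moment}.

By \eqref{fejer}, $w(\theta)$ can only grow if we replace all coordinates of $x$ but one by zero, and then do the same for $y$ and $z$. So Lemma \ref{weyl}(1) applies to $2\theta(e_1e_2e_3)$ for any three basis vectors $e_1,e_2,e_3$ of $\Lam_N$. These products generate $\Lam_{3N}$, which proves (3).
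\end{proof}

\subsection{The number of solutions}
For $a\in\Lam_N^s$, for $I\subset\{1,\dots,s\}$ and for random $x\in\Lam_N^s$, put
$$
\calN(a)=T^{3R}\,\Pb(Q_a(x)=0),\qquad\calN_I(a)=T^{3R}\sup_c\Pb\Bigl(\sum_{i\notin I}a_ix_i^2=c\Bigr).
$$

\begin{Prop}\label{count}
Let $a\in\Lam_N^s$ be random.
\begin{enumerate}
\item If $|I|\leq k$, then $\Ex\,\calN_I(a)\ll1$.
\item There is $c_1>0$ such that for every $Y\geq1$,
$$
\limsup_{T\to\infty}\Pb\bigl(\calN(a)<c_1Y^{-14}\bigr)\ll1/Y.
$$
\end{enumerate}
\end{Prop}

\begin{proof}
We have $\calN_I(a)\leq T^{3R}\int\prod_{i\notin I}|S(\theta,a_i)|\,d\theta$ and $s-k\geq4k_0$. So (1) follows from Lemma \ref{arcs}.

For (2), let $\Psi(u)=\prod_i(\sin\pi u_i/\pi u_i)^2$ on $\RR^R$. Its Fourier transform is $\widehat\Psi(\theta)=\prod_i(1-|\theta_i|)_+$. Put
$$
W(\theta)=\sum_{l\in\ZZ^R}\widehat\Psi\Bigl(\frac{T^3}{H}\Bigl(\theta-\frac lH\Bigr)\Bigr),\qquad
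\calN^H(a)=T^{3R}\int W(\theta)\prod_{i=1}^sS(\theta,a_i)\,d\theta.
$$
For $T^3>2H^2$ we have $0\leq W\leq1$. Replacing $W$ by $1$ in the last formula gives $\calN(a)$. Since $s/4\geq k_0+1$, parts (1) and (2) of Lemma \ref{arcs} show that
$$
\Ex|\calN(a)-\calN^H(a)|\ll\sup_\theta\,(1-W(\theta))w(\theta).
$$
By part (3), the right hand side is $O(\eta+C_\eta/H)$ once $H$ is divisible by all integers up to $C_\eta$. Hence
\begin{equation}\label{minor}
\lim_{H\to\infty}\limsup_{T\to\infty}\Ex|\calN(a)-\calN^H(a)|=0.
\end{equation}

On the other hand, computing the Fourier coefficients of $W$ gives
$$
\calN^H(a)=H^{2R}\,\Ex_x\Bigl[\mathbf 1_{Q_a(x)\in H\Lam_{3N}}\Psi\bigl(HQ_{a/T}(x/T)\bigr)\Bigr].
$$
Fix $H$ and let $T\to\infty$. Then $x/T$ and $x$ modulo $H$ converge in law to independent variables. The first, $x_\infty$, has density $\prod(1-|u_i|)_+$, and the second is uniform. Thus, uniformly in the possible values of $a$,
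$$
\calN^H(a)=\sigma_H(a)\cdot H^R\,\Ex\,\Psi\bigl(HQ_{a/T}(x_\infty)\bigr)+o(1).
$$
By Lemma \ref{complex} with $\delta=1/(2H)$, the second factor is bounded below by a positive constant independent of $H$. Also, $a$ becomes uniform modulo $H$. By Proposition \ref{finite} and Fatou's lemma, for a small enough $c_1$ we get
$$
\limsup_{H\to\infty}\limsup_{T\to\infty}\Pb\bigl(\calN^H(a)<2c_1Y^{-14}\bigr)\leq\vol\{\Delta>Y\}\ll1/Y.
$$
Together with \eqref{minor}, this proves (2).
\end{proof}

\section{Good tuples and proof of Theorem \ref{main}(1),(2)}\label{S:good}

\subsection{The excess}
Choose $C_0\geq1$ such that $g_iu$ and $g_i'u$ have coordinates in $[-C_0T,C_0T]$ whenever $u\in\Lam_{N-h}$ has coordinates in $[-T,T]$. Let $\mathcal B\subset\Lam_N$ be the box of elements with coordinates in $[-C_0T,C_0T]$.

For a family $a_J$ of at most $n$ elements of $\mathcal B$, we define its \emph{excess} by
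$$
\ex(a_J)=T^{2R_{2N}}\,\Pb\Bigl(\sum_{i\in J}a_it_i=0\Bigr),
$$
where the $t_i\in\Lam_N$ are random. By \eqref{peak}, the excess does not increase when $J$ is enlarged. The sum takes $O(T^{2R_{2N}})$ values, and $0$ is the most likely one. Hence $\ex(a_J)\gg1$.

For $|J|\leq k$, let $\Phi(a_J)$ be the expected excess of the family obtained by adding $k-|J|$ random elements of $\Lam_N$ to $a_J$. By Proposition \ref{moment},
\begin{equation}\label{short}
\Phi(a_J)\ll1\qquad\text{if }|J|\leq k-k_0.
\end{equation}

\subsection{Good tuples}
Let $M$ be large. We call an $n$-tuple $a$ of non-zero elements of $\mathcal B$ \emph{good} if
$$
\Phi(a_J)\leq M^{|J|+1}\qquad\text{for all $J$ with }|J|\leq k.
$$
For given $M$ and $T$ there are finitely many good tuples. In what follows $M$ is sufficiently large, and $T$ is sufficiently large in terms of $M$.

We say that a family $t_I$ of $\Lam_N$-valued variables is \emph{$D$-random} if its law is at most $D$ times the law of a family of independent random elements.

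\begin{Lem}\label{persist}
Let $a$ be good, and let $t=(t_i)_{i\in J}$ be such that $t_I$ is $M^{1/2}$-random whenever $|I|\leq k$. Then with probability $1-O(M^{-1/2})$ all exchanges of $a$ by $t$ are good.
\end{Lem}

\begin{proof}
The $t_i$ lie in $\mathcal B$, and each is zero with probability at most $M^{1/2}/T$. Let $I\subset J$ be non-empty, and let $I'$ be disjoint from $I$ with $|I|+|I'|\leq k$. By the definition of $\Phi$,
$$
\Ex\,\Phi(a_{I'},t_I)\leq M^{1/2}\Phi(a_{I'})\leq M^{|I'|+3/2}.
$$
The bound required of $\Phi(a_{I'},t_I)$ is at least $M^{|I'|+2}$. We conclude by Markov's inequality, since the number of pairs $(I,I')$ is bounded.
\end{proof}

\begin{Prop}\label{start}
The symbol $\xi$ is an integral combination of symbols of good tuples.
\end{Prop}

\begin{proof}
Take random $u_1,\dots,u_n\in\Lam_{N-h}$. They are non-zero with probability $1-o(1)$. Writing $g_i/g_i'=g_iu_i/g_i'u_i$, we express $\xi$ through the $2^n$ tuples $a=(\hat g_iu_i)$ with $\hat g_i\in\{g_i,g_i'\}$. By Markov's inequality it suffices to show that $\Ex\,\Phi(a_J)\ll1$ for $|J|\leq k$.

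By \eqref{short} we may assume that $|J|>k-k_0=(2d+1)k_0$. Then $J$ contains $k_0$ disjoint sets $J_\nu$ of $2d+1$ elements. For $\theta\in\operatorname{Hom}(\Lam_{2N},\RR/\ZZ)$ put
$$
p_\nu(\theta)=\Ex_{u,t}\,e\Bigl(\theta\Bigl(\sum_{i\in J_\nu}\hat g_iu_it_i\Bigr)\Bigr)\geq0.
$$
By monotonicity of the excess and H\"older's inequality,
$$
\Ex\,\Phi(a_J)\leq T^{2R_{2N}}\int\prod_\nu p_\nu\leq T^{2R_{2N}}\max_\nu\int p_\nu^{k_0}.
$$
The last integral is the probability that $\sum_{i\in J_\nu}\hat g_iv_i=0$, where the $v_i\in\Lam_{2N-h}$ are independent sums of $k_0$ products of random elements. The $v_i$ have coordinates $O(T^2)$, and by Proposition \ref{moment} they take each value with probability $O(T^{-2R_{2N-h}})$. By \eqref{null}, the linear map $(v_i)\mapsto\sum\hat g_iv_i$ has rank $R_{2N}$. So the probability is $O(T^{-2R_{2N}})$.
\end{proof}

\begin{Prop}\label{goodclosed}
The set of good tuples is closed.
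\end{Prop}

\begin{proof}
Let $G$ be the group generated by the symbols of good tuples, and let $a$ be good. We must show that $\{a\}\in2G$. Divide $\{1,\dots,n\}$ into $s$ blocks of size $b$, and put $\epsilon=1/(100s)$.

We claim first that each block contains a set $J$ with $|J|\geq2k$ such that
\begin{equation}\label{saturated}
\ex(a_{J\setminus I})\leq M^\epsilon\ex(a_J)\qquad\text{for all }I\subset J,\ |I|\leq k.
\end{equation}
Start with the whole block, and remove a violating set $I$ as long as there is one. The initial excess is at least $1/M$, so after $j$ steps the excess is at least $M^{j\epsilon-1}$. As long as $k$ indices remain it is at most $M^{k+1}$, because $a$ is good. Since $b=100s(k+2)k+2k$, the process stops after at most $100s(k+2)$ steps. This proves the claim. Let $J_1,\dots,J_s$ be the resulting sets.

For each $\nu$, choose random elements $(t_i)_{i\in J_\nu}$ of $\Lam_N$, conditioned on the event
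\begin{equation}\label{linear}
\sum_{i\in J_\nu}a_it_i=0.
\end{equation}
We do this independently for different $\nu$. For $I\subset J_\nu$, inequality \eqref{peak} shows that the conditioning multiplies the probability of any value of $t_I$ by at most $\ex(a_{J_\nu\setminus I})/\ex(a_{J_\nu})$. Hence, by \eqref{saturated}, the family $t_I$ is $M^{1/100}$-random for every $I$ which meets each $J_\nu$ in at most $k$ indices.

This applies in particular to each \emph{transversal} $y=(t_{i_1},\dots,t_{i_s})$, where $i_\nu\in J_\nu$. Put $Y=M^{1/50}$. By Lemma \ref{persist} and Proposition \ref{count}, the following two statements hold with probability $1-O(M^{-1/100})$:

\smallskip
a) all exchanges of $a$ by $t$ are good;

b) every transversal $y$ satisfies $\calN(y)\geq c_1Y^{-14}$, and $\calN_I(y)\leq Y$ for all $|I|\leq k$.

\smallskip\noindent
Fix such a $t$. Apply Lemma \ref{exchange} with $\ell=1$ to the relations \eqref{linear}, one block after another. This expresses $\{a\}$ as an integral combination of symbols $\{a'\}$, where $a'$ is a good tuple in which at least one entry of each block has been exchanged. Thus $a'$ contains a transversal $y$.

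Now choose a random $x\in\Lam_N^s$ conditioned on $Q_y(x)=0$. This event has positive probability by b). For $|I|\leq k$, the conditioning multiplies the probability of any value of $x_I$ by at most
$$
\calN_I(y)/\calN(y)\leq c_1^{-1}Y^{15}=c_1^{-1}M^{3/10}\leq M^{1/2}.
$$
Index $x$ by the positions of $y$ in $a'$. By Lemma \ref{persist} we can fix $x$ so that all exchanges of $a'$ by $x$ are good. Lemma \ref{exchange} with $\ell=2$ then shows that $\{a'\}\in2G$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}
By Propositions \ref{start} and \ref{goodclosed} and Section \ref{closed}, the symbol $\xi$ is torsion over $E(X)$. As explained in Section \ref{S:main}, this implies the assertion. Note that $N$, $E$, $M$ and $T$ depend on the symbol, whereas $n(d)$ was fixed in Section \ref{constants}.

\subsection{Proof of Theorem \ref{main}(2)}
Let $n\geq n(d)$ and $F'=F(\sqrt{-1})$. For every prime $\ell$, the $\ell$-cohomological dimension of $F'$ is at most $d+2<n-1$. The $\ell$-torsion of $K^M_n(F')=H^n(F',\ZZ(n))$ is a quotient of $H^{n-1}(F',\ZZ/\ell(n))$. By \cite{Vo} the latter group equals $H^{n-1}(F',\mu_\ell^{\otimes n})$, so it is zero. By (1) it follows that $K^M_n(F')=0$.

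The transfer now shows that $K^M_n(F)$ is killed by $2$. Hence it equals $H^n(F,\ZZ/2)$, again by \cite{Vo}. When $n$ exceeds the $2$-cohomological dimension of $F'$, restriction to the real closures identifies $H^n(F,\ZZ/2)$ with the continuous $\ZZ/2$-valued functions on the space of orderings (cf. \cite[\S7]{Sch}).

\section{General linear groups and proof of Theorem \ref{main}(3),(4)}\label{S:GL}

\subsection{The minimal model}
The rational chains on $\coprod_nBGL_n(F)$ form an $E_\infty$-algebra, graded by the rank $n$. Its minimal model is a free graded-commutative differential algebra. By \cite[Theorem A]{GKRW}, every generator of rank $n$ has homological degree $j\geq2n-2$. The only generator with $j<n$ is the class $\sigma$ of a point in rank $1$.

Let $\calA$ be the quotient of the model by $\sigma$. We grade it by rank and by $i=j-n\geq0$. The differential preserves the rank and lowers $i$ by one. A generator of degree $i$ has rank at most $i+2$. The homology in degree $i$ is
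$$
H_i=\bigoplus_nH_{n+i}(GL_n(F),GL_{n-1}(F);\QQ).
$$
By \cite{NS}, the part of $H_0$ of rank $n$ is $K^M_n(F)\otimes\QQ$. So $H_0$ lives in ranks less than $n_0=n(d)$.

\begin{Lem}\label{ranks}
The space $H_i$ lives in ranks at most $(n_0+3)(i+1)-4$.
\end{Lem}

\begin{proof}
We use induction on $i$, the case $i=0$ being known. Let $S\subset\calA$ be the part of degree $i=0$. It is a free graded-commutative algebra on generators of rank at most $2$, and $\calA$ is a complex of free $S$-modules. Thus there is a spectral sequence
$$
E^2_{p,q}=\Tor^S_p(H_q,\QQ)\Longrightarrow H_{p+q}(\calA\otimes_S\QQ).
$$
All generators of $\calA\otimes_S\QQ$ have positive degree, so its part of degree $i$ lives in ranks at most $3i$. The differentials which reach $E_{0,i}$ come from $E_{p,i+1-p}$ with $p\geq2$. By the Koszul resolution and the induction hypothesis, these terms live in ranks at most
$$
(n_0+3)(i+2-p)-4+2p\leq(n_0+3)i.
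$$
Hence $E^2_{0,i}=H_i\otimes_S\QQ$ lives in ranks at most $(n_0+3)i$, and $H_i$ is generated over $S$ in these ranks. The action of $S$ factors through $H_0$. So $H_i$ lives in ranks at most $(n_0+3)i+n_0-1$, as required.
\end{proof}

This proves Theorem \ref{main}(3).

\subsection{Proof of Theorem \ref{main}(4)}
Let $n\geq(n_0+3)(i+1)$ and $j=n+i$. Applying (3) and \cite{NS} in every rank $n'\geq n$, we see that the map
$$
H_j(GL_{n-1}(F),\QQ)\to H_j(GL(F),\QQ)
$$
is surjective. The $n$-th universal Chern class defines a homomorphism
$$
H_j(GL(F),\QQ)\to H^{2n-j}(F,\QQ(n))=H^{n-i}(F,\QQ(n))
$$
(cf. \cite{Gi}). It vanishes on the homology of $GL_{n-1}(F)$, because a bundle of rank $n-1$ has trivial $n$-th Chern class. Hence it is zero.

On the other hand, its composition with the Hurewicz map from $K_j(F)\otimes\QQ$ is a non-zero multiple of the weight $n$ component of the Chern character. That component is surjective by \cite{Bl} and \cite{Lev}. Therefore $H^{n-i}(F,\QQ(n))=0$.

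\begin{thebibliography}{99}

\bibitem{AKZ} K.~Adiprasito, D.~Kazhdan and T.~Ziegler, \emph{On the Schmidt and analytic ranks for trilinear forms}, preprint (2021).

\bibitem{BT} H.~Bass and J.~Tate, \emph{The Milnor ring of a global field}, Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973, 349--446.

\bibitem{Bl} S.~Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986), 267--304.

\bibitem{BD} J.~Br\"udern and R.~Dietmann, \emph{Random Diophantine equations, I}, Adv. Math. 256 (2014), 18--45.

\bibitem{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem{Gi} H.~Gillet, \emph{Riemann--Roch theorems for higher algebraic $K$-theory}, Adv. Math. 40 (1981), 203--289.

\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

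\bibitem{HB} D.~R.~Heath-Brown, \emph{Zeros of systems of $p$-adic quadratic forms}, Compos. Math. 146 (2010), 271--287.

\bibitem{HS} T.~Hiranouchi and R.~Sugiyama, \emph{Divisibility and torsion in higher Chow groups over arithmetic fields}, arXiv:2609.11178.

\bibitem{Leep} D.~Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. Reine Angew. Math. 679 (2013), 65--73.

\bibitem{Lev} M.~Levine, \emph{Bloch's higher Chow groups revisited}, Ast\'erisque 226 (1994), 235--320.

\bibitem{Mi} J.~Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970), 318--344.

\bibitem{NS} Yu.~Nesterenko and A.~Suslin, \emph{Homology of the full linear group over a local ring, and Milnor's $K$-theory}, Math. USSR-Izv. 34 (1990), 121--145.

\bibitem{RM} S.~L.~Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018), 205--235.

\bibitem{Sch} C.~Scheiderer, \emph{Real and \'etale cohomology}, Lecture Notes in Math. 1588, Springer, 1994.

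\bibitem{Vo} V.~Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. 174 (2011), 401--438.

\end{thebibliography}
\end{document}
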